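\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sym}{\mathbb S}
\newcommand{\A}{\mathbf A}
\newcommand{\V}{\mathbf V}
\newcommand{\E}{\mathcal E}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\rho}{\varrho}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Gradient regularity for planar power-law fluids]{H\"older continuity of the velocity gradient\\ for unsteady power-law fluids in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove H\"older continuity of the velocity gradient for two-dimensional unsteady flows of power-law fluids. The prototype is
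\[
\partial_tu+\Div(u\otimes u)-\Div\big(|\E u|^{p-2}\E u\big)+\nabla\pi=f,\qquad \Div u=0,
\]
where $\E u$ is the symmetric gradient and $1<p<\infty$ is arbitrary. The viscosity is thus allowed to vanish or to become infinite. The result is local and concerns strong solutions. It applies to periodic flows with large data for all $p>1$, and to the interior of flows with no-slip boundary conditions for all $p>2$.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the regularity of solutions to the system
\begin{equation}\label{eq:NS}
\left\{
\begin{aligned}
\partial_tu+\Div(u\otimes u)-\Div\A(\E u)+\nabla\pi&=f\\
\Div u&=0
\end{aligned}
\right.
\qquad\text{in }\Omega_T:=\Omega\times(0,T),
\end{equation}
where $\Omega$ is a bounded domain in $\R^2$ or the torus $\T^2$. The unknowns are the velocity $u$ and the pressure $\pi$ of an incompressible fluid, and $\E u=\frac12(\nabla u+\nabla u^{\top})$. The stress is modelled on
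\[
\A(P)=(\mu+|P|)^{p-2}P,\qquad 1<p<\infty,\quad\mu\ge0.
\]
Our aim is to show that $\nabla u$ is H\"older continuous. The case of main interest is the pure power law $\mu=0$, in which the system is degenerate for $p>2$ and singular for $p<2$.

For the parabolic $p$-Laplace system, H\"older continuity of the gradient is a classical theorem of DiBenedetto \& Friedman \cite{DF}, see also \cite{DiB}. Its proof, like that of its elliptic predecessor by Uhlenbeck \cite{U}, uses that a function of $|\nabla u|$ is a subsolution of a scalar equation. No such property is known once $\nabla u$ is replaced by $\E u$ or a pressure is present. Consequently, much less is known about the regularity of solutions to \eqref{eq:NS} than about their existence, for which we refer to Ladyzhenskaya \cite{Lad}, Lions \cite{Lions} and \cite{MNRR,DRW}.

In two dimensions, Ne\v cas \& \v Sver\'ak \cite{NS} found another route for uniformly parabolic systems. They improved the natural bound $\partial_tu\in L^\infty(L^2)$ to $\partial_tu\in L^\infty(L^{2+\varepsilon})$ and then applied elliptic theory on each time slice. Fluids with quadratic growth were treated by Seregin \cite{Ser}. Kaplick\'y, M\'alek \& Star\'a \cite{KMS} obtained H\"older continuous gradients for periodic shear-thinning flows with $p>\frac43$, and Kaplick\'y \cite{K} did so for no-slip conditions and $2\le p<4$. These results require $\mu>0$. Indeed, the gain $\varepsilon$ depends on the ratio between the largest and the smallest viscosity, and for $\mu=0$ this ratio can be infinite even if the flow is smooth.

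For stationary planar flows the case $\mu=0$ is understood. Diening, Kaplick\'y \& Schwarzacher \cite{DKS} proved BMO and Campanato estimates for the stress. For an unsteady flow with $\partial_tu\in L^\infty(L^2)$, their theorem bounds the mean oscillation of $\A(\E u)$ on time slices, which is just short of boundedness of the gradient. Further results on the time derivative are due to Frehse \& Schwarzacher \cite{FS} and Burczak \& Kaplick\'y \cite{BK}. To the best of our knowledge, continuity of $\nabla u$ for the unsteady pure power law has remained open for every $p\ne2$. We prove it for all $p\in(1,\infty)$.

\subsection{Statement of the results}

Let $\Sym$ be the space of symmetric $2\times2$ matrices. We assume that $\A\colon\Sym\to\Sym$ satisfies $\A(0)=0$ and
\begin{equation}\label{ass:A}
\left\{
\begin{aligned}
(\A(P)-\A(Q)):(P-Q)&\ge\nu(\mu+|P|+|Q|)^{p-2}|P-Q|^2,\\
|\A(P)-\A(Q)|&\le L(\mu+|P|+|Q|)^{p-2}|P-Q|
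\end{aligned}
\right.
\end{equation}
for all $P\neq Q$, where $1<p<\infty$, $\mu\in[0,1]$ and $0<\nu\le L$. For the force we assume
\begin{equation}\label{ass:f}
f\in C^{0,\kappa_o}\big([0,T];L^q(\Omega)\big)\qquad\text{for some }q\in(2,\infty),\ \kappa_o\in(0,1].
\end{equation}

\begin{definition}
A map $u\in L^\infty(0,T;L^2(\Omega))\cap L^p(0,T;W^{1,p}(\Omega))$ with $\Div u=0$ is a weak solution of \eqref{eq:NS} if
\[
\iint_{\Omega_T}\big[-u\cdot\partial_t\varphi+(\A(\E u)-u\otimes u):\E\varphi\big]\dd x\dd t=\iint_{\Omega_T}f\cdot\varphi\dd x\dd t
\]
for all $\varphi\in C_0^\infty(\Omega_T,\R^2)$ with $\Div\varphi=0$. It is a strong solution if in addition
\begin{equation}\label{ass:u}
u\in L^\infty(\Omega_T)\cap L^\infty\big(0,T;W^{1,p}(\Omega)\big),\qquad\partial_tu\in L^\infty\big(0,T;L^2(\Omega)\big).
\end{equation}
\end{definition}

The main theorem involves no initial or boundary conditions.

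\begin{theorem}\label{thm:main}
Let $1<p<\infty$ and assume \eqref{ass:A} and \eqref{ass:f}. There is $\alpha\in(0,1)$, depending only on $p,\nu,L,q$ and $\kappa_o$, such that every strong solution of \eqref{eq:NS} satisfies
\[
\nabla u\in C^{0,\alpha}_{\mathrm{loc}}(\Omega_T).
\]
\end{theorem}

For the standard initial value problems, \eqref{ass:u} can be verified at positive times. This gives the following unconditional result.

\begin{theorem}\label{thm:global}
Let $f=0$, and let $\A$ satisfy \eqref{ass:A} and be the gradient of a function on $\Sym$, as is the case for the model law.
\begin{itemize}
\item[(i)] Let $\Omega=\T^2$ and $1<p<\infty$. For every divergence-free $u_o\in W^{1,2}(\T^2)$ there is exactly one weak solution $u\in L^\infty(0,T;W^{1,2}(\T^2))$ with $u(0)=u_o$, and it satisfies $\nabla u\in C^{0,\alpha}_{\mathrm{loc}}(\T^2\times(0,T))$. If $p\ge2$, every periodic weak solution satisfies this conclusion.
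\item[(ii)] Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and $p>2$. For every $u_o$ in the $L^2$-closure of the divergence-free test fields there is a weak solution with $u(0)=u_o$ and $u=0$ on $\partial\Omega\times(0,T)$ such that $\nabla u\in C^{0,\alpha}_{\mathrm{loc}}(\Omega_T)$.
\end{itemize}
In both cases $\alpha=\alpha(p,\nu,L)>0$.
\end{theorem}

\begin{remark}
A local result needs some hypothesis on the time dependence. If $H(t)\in\Sym$ is trace free, bounded and measurable, then $u=H(t)x$ is a weak solution with $f=0$, and its gradient need not be continuous. We also point out that Theorem~\ref{thm:global}\,(ii) makes no assertion at the lateral boundary.
\end{remark}

\subsection{Technical novelties and plan of the paper}

If we apply $\E$ to the system and omit lower order terms, the stress $S=\A(\E u)$ formally solves
\[
\partial_t\A^{-1}(S)=\E(\Div S-\nabla\pi).
\]
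This is a system of porous medium type, since its degeneracy is governed by the size of the unknown $S$. We use an intrinsic geometry resembling the one that Moring, Scheven, Schwarzacher \& Singer \cite{MSSS} used for porous medium systems at the lateral boundary. It builds on DiBenedetto's intrinsic scaling \cite{DiB} and on the families of cylinders in \cite{Sch,GS}. In \cite{MSSS} the scaling parameter varies with the centre and the radius, and it is coupled to the sum of two quantities: the deviation of the solution from a reference datum, and the size of that datum. Here the mean stress corresponds to the datum and a bound $\sigma$ for the mean oscillation of $S$ to the deviation. This leads to cylinders of duration $\tau=\theta^{2-p}\rho^2$ with
\[
\theta^{p-1}=\mu^{p-1}+\sigma+\big|(S(t_o))_{B_\rho}\big|.
\]
As in \cite{MSSS}, a gluing lemma carries the coupling from one time slice to the others. The degenerate regime $\theta^{p-1}\approx\sigma$ and the non-degenerate regime $\theta^{p-1}\gg\sigma$ can then be treated together.

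Following \cite{NS}, we aim at an improvement for $\partial_tu$, which will be a power decay of $\int_{B_\rho}|\partial_tu|^2\dd x$. There are two obstacles. The first is that the Caccioppoli inequality for $\partial_tu$ contains the integral of $|\E u|^{p-2}|\partial_tu|^2$, which we cannot control, in particular for $p<2$. We replace it by an inequality of the form
\begin{equation}\label{eq:intro}
y(t)+\frac{\|V(t)-V(s)\|_{L^2}^2}{c\,(t-s)}\le y(s)+c\,\sigma^2\Big(\frac{t-s}{\tau}\Big)^{\kappa^2},
\end{equation}
in which $y$ is a localized version of $\|\partial_tu\|_{L^2}^2$ and $V=(\mu+|\E u|)^{(p-2)/2}\E u$. The error is not additive in time, but it is summable over geometric sequences of intervals. The proof uses second differences in time, an idea from \cite{FS}, and the local pressure projection of Wolf \cite{W}.

The second obstacle is the lack of a Korn inequality with the weight $|\E u|^{p-2}$, which rules out the usual reverse H\"older inequality. We use a stopping time argument instead. By \eqref{eq:intro}, the field $V$ can move appreciably in only a bounded number of the cylinders shrinking to a point. In any other cylinder, a difference quotient of $u$ in time is almost a rigid motion and hence carries little energy near the centre. A second use of \eqref{eq:intro} transports this smallness to the vertex.

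Section~\ref{sec:prelim} contains algebraic inequalities and the stationary theory. The gluing lemma and \eqref{eq:intro} are proved in Section~\ref{sec:energy}, and the smallness of the time derivative in Section~\ref{sec:korn}. In Section~\ref{sec:proof} we construct the cylinders and prove Theorem~\ref{thm:main}. Theorem~\ref{thm:global} is deduced in Section~\ref{sec:global}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Balls $B_\rho$ are centred at a point $x_o$ that is clear from the context. For $z_o=(x_o,t_o)$ we put
\[
Q_\rho^{(\theta)}(z_o):=B_\rho\times\Lambda_\rho^{(\theta)}(t_o),\qquad\Lambda_\rho^{(\theta)}(t_o):=[t_o-\theta^{2-p}\rho^2,t_o].
\]
We write $(F)_B$ for the mean of $F$ over $B$, and
\[
\|F\|_\rho:=\|F\|_{L^2(B_\rho)},\qquad[F]_B:=\sup_{B'\subset B}\fint_{B'}|F-(F)_{B'}|\dd x,
\]
where the supremum is taken over balls. For functions of time we abbreviate
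\[
F_s^t:=F(t)-F(s),\qquad D_hF(t):=\tfrac1h\big(F(t+h)-F(t)\big).
\]
Moreover,
\[
\V(P):=(\mu+|P|)^{\frac{p-2}2}P,\qquad S:=\A(\E u),\qquad V:=\V(\E u),\qquad m:=\frac{p-2}{p-1}<1.
\]
Unless stated otherwise, constants $c$ depend only on $p,\nu,L$ and on an exponent $\kappa$ that will be fixed in Lemma~\ref{lem:start}. The symbol $\approx$ means comparability up to such constants. Constants $C$ may also depend on the solution, the data and the sets under consideration.

\subsection{Auxiliary tools}

It is well known, see e.g.\ \cite{DE}, that \eqref{ass:A} implies
\begin{equation}\label{eq:equiv}
\begin{gathered}
|\V(P)-\V(Q)|^2\approx(\A(P)-\A(Q)):(P-Q)\approx|\A(P)-\A(Q)|\,|P-Q|,\\
|\A(P)-\A(Q)|\approx(\mu+|P|+|Q|)^{p-2}|P-Q|,\\
\mu^{p-1}+|\A(P)|\approx(\mu+|P|)^{p-1}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:four}
For all $P_1,\dots,P_4\in\Sym$ we have
\[
|\A(P_1)-\A(P_2)|\,|P_3-P_4|\le c\sum_{i=2}^4|\V(P_i)-\V(P_1)|^2.
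\]
\end{lemma}

\begin{proof}
Let $d=\max_i|P_i-P_1|$. We have $\mu+|P_1|+|P_i|\approx\mu+|P_1|+|P_i-P_1|$, and $t\mapsto(\mu+|P_1|+t)^{p-2}t$ is increasing. Hence the left-hand side is at most $c(\mu+|P_1|+d)^{p-2}d^2$. This is comparable to the term on the right for which $|P_i-P_1|=d$.
\end{proof}

The next lemma explains the choice of the coupling. In intrinsic units, increments of $\V$ control those of the stress and of the strain, whatever the ratio of $\sigma$ and $\theta^{p-1}$ is.

\begin{lemma}\label{lem:alg}
There are $\gamma\in(0,\frac12]$ and $N\ge1$, depending only on $p$, with the following property. Let $\sigma>0$, $S_o\in\Sym$ and $\theta^{p-1}=\mu^{p-1}+\sigma+|S_o|$. Then all $P,Q\in\Sym$ satisfy
\[
\frac{|\A(P)-\A(Q)|+\theta^{p-2}|P-Q|}{\sigma}\le cX^N\bigg(\frac{\theta^{p-2}|\V(P)-\V(Q)|^2}{\sigma^2}\bigg)^{\frac\gamma2},
\]
where $X:=1+\sigma^{-1}\big(|\A(P)-S_o|+|\A(Q)-S_o|\big)$.
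\end{lemma}

\begin{proof}
Let $P\ne Q$. We denote the bracket on the right by $\mathsf v^2$ and put
\[
\mathsf s=\frac{|\A(P)-\A(Q)|}\sigma,\qquad\mathsf e=\frac{\theta^{p-2}|P-Q|}\sigma,\qquad b=\frac{\mu^{p-1}+|\A(P)|+|\A(Q)|}{\theta^{p-1}}.
\]
By \eqref{eq:equiv} we have $\mathsf s\approx b^m\mathsf e$ and $\mathsf v^2\approx\mathsf s\,\mathsf e$. The triangle inequality gives $\mathsf s\le X$ and $b\le3X$, as well as $\theta^{p-1}\le b\theta^{p-1}+\sigma X$ and $\sigma\mathsf s\le b\theta^{p-1}$. The last two inequalities yield $1\le b(1+X/\mathsf s)$. Therefore
\[
\frac{\mathsf s}{2X}\le b\le3X.
\]
With $m_\pm=\max\{\pm m,0\}$ we obtain, for either sign of $m$,
\[
\mathsf s^{2+m_-}\le cX^{|m|}\mathsf v^2\qquad\text{and}\qquad\mathsf e\le cX^{|m|}\mathsf s^{1-m_+}.
\]
Since $\mathsf s\le X$, the second bound implies $\mathsf s+\mathsf e\le cX^{|m|+1}\mathsf s^{(1-m_+)/2}$. The first one now gives the claim with $\gamma=(1-m_+)/(2+m_-)$.
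\end{proof}

We will use the John--Nirenberg inequality $\fint_B|F-(F)_B|^k\dd x\le c(k)[F]_B^k$ for $1\le k<\infty$, and Korn's inequalities on balls. In particular, every $z\in W^{1,2}(B_r,\R^2)$ satisfies $\|z-\mathsf r\|_r\le cr\|\E z\|_r$ for some affine map $\mathsf r$. Since $\|\mathsf r\|_{\delta r}\le c\delta\|\mathsf r\|_r$ for $\delta\in(0,1]$, it follows that
\begin{equation}\label{eq:korn}
\|z\|_{\delta r}\le c\delta\|z\|_r+cr\|\E z\|_r .
\end{equation}

\subsection{The stationary system and the pressure}

For $\omega\colon(0,\infty)\to(0,\infty)$, let $[F]_{\omega,B}$ be defined like $[F]_B$, with the mean oscillation over a ball of radius $s$ divided by $\omega(s)$. We need the main result of \cite{DKS}, specialized to \eqref{ass:A}.

\begin{theorem}[\cite{DKS}]\label{thm:DKS}
There are $\beta\in(0,1)$ and $c$, depending only on $p,\nu,L$, such that the following holds. Let $\omega$ be non-decreasing and $s^{-\beta}\omega(s)$ non-increasing. Suppose that $u\in W^{1,p}(B_{2r},\R^2)$ is a weak solution of
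\[
-\Div\A(\E u)+\nabla\pi=\Div G,\qquad\Div u=0\qquad\text{in }B_{2r}\subset\R^2,
\]
where $G\colon B_{2r}\to\Sym$ and $[G]_{\omega,B_{2r}}<\infty$. Then
\[
[S]_{\omega,B_r}\le c\,[G]_{\omega,B_{2r}}+\frac c{\omega(r)}\fint_{B_{2r}}|S-(S)_{B_{2r}}|\dd x.
\]
\end{theorem}

\begin{lemma}\label{lem:stat}
Let $u\in W^{1,p}(B_r,\R^2)$ solve the stationary system in $B_r$ with right-hand side $g+\Div G_o$, where $g\in L^2(B_r,\R^2)$ and $G_o\in L^\infty(B_r,\Sym)$. Then for $\delta\in(0,\frac12]$ we have
\[
[S]_{B_{\delta r}}\le c\delta^\beta\fint_{B_r}|S-(S)_{B_r}|\dd x+c\|g\|_r+c\|G_o\|_{L^\infty(B_r)}.
\]
\end{lemma}

\begin{proof}
Let $\phi$ be the Newtonian potential with $\Delta\phi=g\chi_{B_r}$, and let $G_1=2\E\phi-(\Div\phi)I$. Then $\Div G_1=g$ in $B_r$. Poincar\'e's inequality in the plane gives $[G_1]_{B_r}\le c\|\nabla G_1\|_r\le c\|g\|_r$. Now apply Theorem~\ref{thm:DKS} with $r/2$ in place of $r$, $G=G_o+G_1$ and $\omega(s)=\max\{s,\delta r\}^\beta$.
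\end{proof}

Finally, we recall the pressure projection from \cite{W}, of which we need only the Hilbert space case. For $F\in W^{-1,2}(B_\rho,\R^2)$, let $\Pi F\in L^2(B_\rho)$ be the pressure with mean zero in the Stokes problem
\[
-\Delta\phi+\nabla\Pi F=F,\qquad\Div\phi=0,\qquad\phi\in W^{1,2}_0(B_\rho,\R^2).
\]
The operator $\Pi$ is linear. If $F$ vanishes on divergence-free test fields, then $\phi=0$ and $F=\nabla\Pi F$. For $G,z\in L^2(B_\rho)$ we have
\begin{equation}\label{eq:Pi1}
\|\Pi\Div G\|_\rho\le c\|G\|_\rho,\qquad\rho^{-1}\|\Pi z\|_\rho+\|\nabla\Pi z\|_{\rho/2}\le c\|z\|_\rho.
\end{equation}
The gradient bound is Caccioppoli's inequality for $\Delta\Pi z=\Div z$. If $\Div z=0$, then $\Pi z$ is harmonic, so that
\begin{equation}\label{eq:Pi2}
\sup_{B_{\rho/2}}\big(\rho|\nabla\Pi z|+\rho^2|\nabla^2\Pi z|\big)\le c\|z\|_\rho.
\end{equation}

\section{Energy estimates}\label{sec:energy}

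\subsection{Estimates for curves in a Hilbert space}

We first prove the inequality \eqref{eq:intro} in an abstract form, because it will be used twice.

\begin{lemma}\label{lem:abstract}
Let $I$ be a compact interval, $\tau\ge|I|$, $\kappa\in(0,\frac14]$ and $W,\Gamma>0$. Let $v$ and $U$ be curves on $I$ with values in Hilbert spaces, such that $U$ is continuous and $v$ is Lipschitz with $\|v'\|\le W$. Suppose that for all $t_1,t_2$ outside a null set and all $t_3,t_4\in I$,
\begin{align}
\big\langle(v')_{t_1}^{t_2},v_{t_1}^{t_2}\big\rangle+\|U_{t_1}^{t_2}\|^2&\le W^2|t_2-t_1|\Big(\frac{|t_2-t_1|}\tau\Big)^\kappa,\label{eq:a}\\
\big|\big\langle(v')_{t_1}^{t_2},v_{t_3}^{t_4}\big\rangle\big|&\le\Gamma\sum_{i=2}^4\|U_{t_1}^{t_i}\|^2+W^2|t_4-t_3|\Big(\frac{|t_2-t_1|}\tau\Big)^\kappa.\label{eq:b}
\end{align}
Then there is $c=c(\kappa,\Gamma)$ such that
\begin{equation}\label{eq:i}
\int_{t_-}^{t_+-h}\|v'-D_hv\|^2\dd t\le cW^2\Big(h+(t_+-t_-)\Big(\frac h\tau\Big)^\kappa\Big)
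\end{equation}
whenever $[t_-,t_+]\subset I$ and $0<h<t_+-t_-$. Moreover, all Lebesgue points $s<t$ of $v'$ in $I$ satisfy
\begin{equation}\label{eq:ii}
\|v'(t)\|^2+\frac{\|U_s^t\|^2}{t-s}\le\|v'(s)\|^2+cW^2\Big(\frac{t-s}\tau\Big)^{\kappa^2}.
\end{equation}
At the endpoints of $I$, Lebesgue points are understood in the one-sided sense.
\end{lemma}

\begin{proof}
Passing to $v(\tau\,\cdot)/(W\tau)$ and $U(\tau\,\cdot)/(W\sqrt\tau)$, we may assume that $W=\tau=1$.

\emph{Step 1: First differences.} By \eqref{eq:a} we have $\frac{\mathrm d}{\mathrm dt}\|D_hv\|^2+2\|D_hU\|^2\le2h^{\kappa-1}$ almost everywhere. Hence
\begin{equation}\label{eq:first}
\|D_hv(t)\|^2+2\int_s^t\|D_hU\|^2\le\|D_hv(s)\|^2+2(t-s)h^{\kappa-1}
\end{equation}
if $s\le t$ and $s,t+h\in I$. Let $\ell=t_+-t_-$. Since $\|D_kv\|\le1$, we obtain
\begin{equation}\label{eq:firstU}
\int_{t_-}^{t_+-k}\|U_t^{t+k}\|^2\dd t\le k^2+\ell k^{1+\kappa}\qquad\text{for }0<k<\ell.
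\end{equation}

\emph{Step 2: Second differences.} For $t\in[t_-,t_+-2k]$ let
\[
z(t):=v_{t+k}^{t+2k}-v_t^{t+k}=\int_0^k(v')_{t+r}^{t+r+k}\dd r.
\]
We take the scalar product of these two expressions for $z(t)$, apply \eqref{eq:b} twice and integrate in $t$. For fixed $r$, each increment of $U$ that occurs has a step of length at most $2k$ that is independent of $t$. Thus \eqref{eq:firstU} gives $\int\|z\|^2\dd t\le ck(k^2+\ell k^{1+\kappa})$. Since $z=2k(D_{2k}v-D_kv)$, this means that
\[
\int_{t_-}^{t_+-2k}\|D_{2k}v-D_kv\|^2\dd t\le c(k+\ell k^\kappa).
\]
Summing the square roots over $k=2^{-j}h$, $j\ge1$, proves \eqref{eq:i}.

\emph{Step 3: Comparison of averages.} Let $y=\|v'\|^2\le1$. For an interval $J=[t_-,t_+]\subset I$ and $h\le\frac12|J|$, put $J_h=[t_-,t_+-h]$. By \eqref{eq:i},
\begin{equation}\label{eq:avg}
\bigg|\fint_Jy-\fint_{J_h}\|D_hv\|^2\bigg|\le c\Big(\frac h{|J|}+h^\kappa\Big)^{\frac12}.
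\end{equation}
Given $d\in(0,1]$, we now choose
\[
\ell=\tfrac14d^{1+\kappa/2},\qquad h=\tfrac18d^{1+\kappa}.
\]
Then $h\le\ell/2$ and $(h/\ell+h^\kappa)^{1/2}+dh^{\kappa-1}\le cd^{\kappa^2}$. Let $J,J'\subset I$ be intervals of length at least $\ell$ that lie in a common interval of length $d$ and satisfy $\max J\le\min J'$. We average \eqref{eq:first} over $s\in J_h$ and $t\in J'_h$ and use \eqref{eq:avg}. The result is
\begin{equation}\label{eq:windows}
\fint_{J'}y+2\int_{\max J}^{\min J'}\|D_hU\|^2\le\fint_Jy+cd^{\kappa^2}.
\end{equation}

\emph{Step 4: Pointwise estimate.} Let $s<t$ be Lebesgue points and $d=t-s$. We divide $(s,t)$ at the points $s+2^{-j}d$ and $t-2^{-j}d$, $j\ge1$. Of any two adjacent intervals, each takes up at least one third of their union. Hence \eqref{eq:windows} applies to them, with $d$ replaced by the length of the union. The errors form two geometric series, and the averages converge to $y(s)$ and $y(t)$ at the two ends. This shows
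\begin{equation}\label{eq:mono}
y(t)\le y(s)+c(t-s)^{\kappa^2}.
\end{equation}
Next we apply \eqref{eq:windows} to $J=[s,s+\ell]$ and $J'=[t-\ell,t]$. By \eqref{eq:mono} we have $\fint_Jy\le y(s)+cd^{\kappa^2}$ and $y(t)\le\fint_{J'}y+cd^{\kappa^2}$. Therefore
\[
y(t)+2\int_{s+\ell}^{t-\ell}\|D_hU\|^2\le y(s)+cd^{\kappa^2}.
\]
Finally, \eqref{eq:a} and the continuity of $U$ give $\|U_{t_1}^{t_2}\|^2\le3|t_2-t_1|$ for all $t_1,t_2\in I$. Consequently,
\[
\int_{s+\ell}^{t-\ell}D_hU=\fint_{t-\ell}^{t-\ell+h}U-\fint_{s+\ell}^{s+\ell+h}U
\]
differs from $U_s^t$ by at most $c\sqrt\ell$. It follows that $\|U_s^t\|^2\le2d\int_{s+\ell}^{t-\ell}\|D_hU\|^2+c\ell$.Since $\ell/d\le d^{\kappa^2}$, we arrive at \eqref{eq:ii}.
\end{proof}

\subsection{Estimates on intrinsic cylinders}\label{sec:intrinsic}

Here and in Section~\ref{sec:korn}, the convective term is regarded as a part of the force. Thus $u$ is a weak solution of
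\begin{equation}\label{eq:Stokes}
\partial_tu-\Div S+\nabla\pi=g,\qquad\Div u=0
\end{equation}
in a space-time cylinder, on which we assume that
\begin{equation}\label{eq:standing}
u\in C^0(W^{1,2}),\qquad S,V,g\in C^0(L^2),\qquad\partial_tu\in L^\infty(L^2).
\end{equation}
Then \eqref{eq:Stokes} holds on almost every time slice. By a Lebesgue time we mean a Lebesgue point of the $L^2$-valued map $t\mapsto\partial_tu(t)$. We start with a Caccioppoli inequality for the difference of two slices.

\begin{lemma}\label{lem:cacc}
Suppose that \eqref{eq:Stokes} holds in $B_{2\rho}$ at the times $s$ and $t$, and that $u,\nabla u,S,g$ and $\partial_tu$ belong to $L^2(B_{2\rho})$ at these times. Then
\[
\|V_s^t\|_\rho^2\le c\Big(\rho^{-1}\|S_s^t\|_{2\rho}+\|(\partial_tu)_s^t\|_{2\rho}+\|g_s^t\|_{2\rho}\Big)\|u_s^t\|_{2\rho}.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the operator for $B_{2\rho}$. The distribution $F=(\partial_tu-\Div S-g)_s^t$ satisfies $F=\nabla\Pi F$. We test this identity with $\eta u_s^t$, where $\eta\in C_0^\infty(B_{2\rho},[0,1])$, $\eta=1$ on $B_\rho$ and $|\nabla\eta|\le2/\rho$. This gives
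\[
\int\eta\,S_s^t:\E u_s^t=-\int S_s^t:(u_s^t\otimes\nabla\eta)-\int\eta\,(\partial_tu-g)_s^t\cdot u_s^t-\int\Pi F\,u_s^t\cdot\nabla\eta.
\]
The claim follows from \eqref{eq:equiv} and \eqref{eq:Pi1}.
\end{proof}

Let $\gamma$ be the exponent from Lemma~\ref{lem:alg}, and let $\kappa\in(0,\gamma/2]$. In particular, $\kappa\le\frac14$.

\begin{definition}\label{def:intrinsic}
Let $\sigma>0$. A cylinder $Q_\rho^{(\theta)}(z_o)$ of duration $\tau=\theta^{2-p}\rho^2$ is called $\sigma$-intrinsic if $B_{2\rho}\times\Lambda_\rho^{(\theta)}(t_o)$ lies in the domain of $u$, if
\begin{equation}\label{eq:coupling}
\theta^{p-1}=\mu^{p-1}+\sigma+\big|(S(t_o))_{B_\rho}\big|,
\end{equation}
and if for almost all $s,t\in\Lambda_\rho^{(\theta)}(t_o)$
\begin{equation}\label{eq:sigma}
[S(t)]_{B_{2\rho}}\le\sigma,\qquad\|\partial_tu(t)\|_{2\rho}\le\sigma,\qquad\|g_s^t\|_{2\rho}\le\sigma\Big(\frac{|t-s|}\tau\Big)^\kappa.
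\end{equation}
\end{definition}

By continuity, the first and the last bound in \eqref{eq:sigma} hold at all times. The following gluing lemma shows that the coupling persists for a fixed fraction of the duration.

\begin{lemma}\label{lem:glue}
There is $c_o=c_o(p,\nu,L)\in(0,1)$ such that, on every $\sigma$-intrinsic cylinder $Q_\rho^{(\theta)}(z_o)$ and for all $s,t\in[t_o-c_o\tau,t_o]$,
\begin{equation}\label{eq:glue}
\frac{\|S_s^t\|_\rho+\theta^{p-2}\|\E u_s^t\|_\rho}{\sigma\rho}\le c\bigg(\frac{\|V_s^t\|_\rho^2}{\sigma^2\tau}\bigg)^{\frac\gamma2}\le c\Big(\frac{|t-s|}\tau\Big)^{\frac\gamma2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $S_o=(S(t_o))_{B_\rho}$. Let $I\subset\Lambda_\rho^{(\theta)}(t_o)$ be the largest interval that ends at $t_o$ and on which $|(S(t))_{B_\rho}-S_o|\le\sigma$. It has positive length by continuity. For $t\in I$ and $1\le k<\infty$, the John--Nirenberg inequality yields
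\begin{equation}\label{eq:JN}
\fint_{B_{2\rho}}|S(t)-S_o|^k\dd x\le c(k)\sigma^k.
\end{equation}
In particular, $\|S_s^t\|_{2\rho}\le c\sigma\rho$ for $s,t\in I$. Since also $\|u_s^t\|_{2\rho}\le\sigma|t-s|$, Lemma~\ref{lem:cacc} gives
\[
\|V_s^t\|_\rho^2\le c\sigma^2|t-s|
\]
for almost all, and hence all, $s,t\in I$. This is the second inequality in \eqref{eq:glue}.

For the first one, we apply Lemma~\ref{lem:alg} with $P=\E u(x,t)$ and $Q=\E u(x,s)$, square and average over $B_\rho$. By H\"older's inequality and \eqref{eq:JN}, the resulting right-hand side is at most
\[
c\bigg(\fint_{B_\rho}X^{\frac{2N}{1-\gamma}}\dd x\bigg)^{1-\gamma}\bigg(\frac{\theta^{p-2}}{\sigma^2}\fint_{B_\rho}|V_s^t|^2\dd x\bigg)^\gamma\le c\bigg(\frac{\|V_s^t\|_\rho^2}{\sigma^2\tau}\bigg)^\gamma.
\]
Thus \eqref{eq:glue} holds on $I$. It implies that $|(S(t))_{B_\rho}-S_o|\le c\sigma((t_o-t)/\tau)^{\gamma/2}$ on $I$. We choose $c_o$ so small that this bound is at most $\sigma/2$ for $t_o-t\le c_o\tau$. Then the maximality of $I$ forces $[t_o-c_o\tau,t_o]\subset I$.
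\end{proof}

We can now prove the energy estimate for the time derivative. Let $\Pi$ be the operator for $B_\rho$. Fix $\zeta\in C_0^\infty(B_{\rho/2},[0,1])$ with $\zeta=1$ on $B_{\rho/4}$ and $|\nabla\zeta|\le8/\rho$, and set
\begin{equation}\label{eq:y}
y_\rho(t):=\int_{B_\rho}\zeta^2\big|\partial_tu(t)-\nabla\Pi\partial_tu(t)\big|^2\dd x.
\end{equation}

\begin{lemma}\label{lem:energy}
Let $Q_\rho^{(\theta)}(z_o)$ be $\sigma$-intrinsic and $I=[t_o-c_o\tau,t_o]$. Then for all Lebesgue times $s<t$ in $I$ we have $y_\rho(s)\le c\sigma^2$ and
\begin{equation}\label{eq:energy}
y_\rho(t)+\frac{\|V_s^t\|_{\rho/4}^2}{c\,(t-s)}\le y_\rho(s)+c\sigma^2\Big(\frac{t-s}\tau\Big)^{\kappa^2}.
\end{equation}
Moreover, if $[t_-,t_+]\subset I$ and $0<h\le\frac12(t_+-t_-)$, then
\begin{equation}\label{eq:diff}
\fint_{t_-}^{t_+-h}y_\rho\dd t\le c\fint_{t_-}^{t_+-h}\|D_hu\|_\rho^2\dd t+c\sigma^2\bigg(\frac h{t_+-t_-}+\Big(\frac h\tau\Big)^\kappa\bigg).
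\end{equation}
\end{lemma}

\begin{proof}
The field $w=u-\nabla\Pi u$ is divergence free. By \eqref{eq:Pi1}, the curve $v=\zeta w$ is Lipschitz in $L^2(B_\rho)$, and $\|v'\|^2=y_\rho\le c\sigma^2$. Applying $\mathrm{Id}-\nabla\Pi$ to \eqref{eq:Stokes}, we find that at almost every time
\[
\partial_tw=\Div S-\nabla\Pi\Div S+g-\nabla\Pi g.
\]
We subtract these identities at two times $t_1,t_2\in I$ and test with $\zeta^2w_{t_3}^{t_4}$. This leads to
\[
\big\langle(v')_{t_1}^{t_2},v_{t_3}^{t_4}\big\rangle=-\int\zeta^2S_{t_1}^{t_2}:\E u_{t_3}^{t_4}\dd x+\mathcal R,
\]
with the remainder
\begin{align*}
\mathcal R&=\int S_{t_1}^{t_2}:\big(\zeta^2\nabla^2\Pi u_{t_3}^{t_4}-w_{t_3}^{t_4}\otimes\nabla\zeta^2\big)\dd x\\
&\quad+\int\Big(\big(\Pi\Div S_{t_1}^{t_2}\big)\nabla\zeta^2+\zeta^2(g-\nabla\Pi g)_{t_1}^{t_2}\Big)\cdot w_{t_3}^{t_4}\dd x.
\end{align*}
Using first \eqref{eq:Pi1} and \eqref{eq:Pi2}, and then \eqref{eq:sigma}, \eqref{eq:glue} and $\kappa\le\gamma/2$, we get
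\[
|\mathcal R|\le c\big(\rho^{-1}\|S_{t_1}^{t_2}\|_\rho+\|g_{t_1}^{t_2}\|_\rho\big)\|u_{t_3}^{t_4}\|_\rho\le c\sigma^2|t_4-t_3|\Big(\frac{|t_2-t_1|}\tau\Big)^\kappa.
\]
Take $U=c^{-1}\zeta V$ and $W=c\sigma$ with $c$ large enough. Then \eqref{eq:a} follows from \eqref{eq:equiv}, and \eqref{eq:b} follows from Lemma~\ref{lem:four}, with $\Gamma=\Gamma(p,\nu,L)$. Hence Lemma~\ref{lem:abstract} applies. Estimate \eqref{eq:ii} gives \eqref{eq:energy}. Estimate \eqref{eq:i}, together with $\|D_hv\|\le c\|D_hu\|_\rho$, gives \eqref{eq:diff}.
\end{proof}

\section{A Korn--Poincar\'e type inequality}\label{sec:korn}

We show that $\partial_tu$ has little energy near the vertex of a cylinder if $V$ is almost constant during a suitable earlier interval.

\begin{lemma}\label{lem:small}
Let $\delta\in(0,\frac14]$ and $\rho=\delta r$, and let $t_o$ be a Lebesgue time. Consider two $\sigma$-intrinsic cylinders with vertex $z_o$ and radii $\rho$ and $r$, whose durations satisfy $\delta^4\tau_r\le\tau_\rho\le\tau_r$. Put $d=c_o\delta\tau_\rho$ and assume that
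\begin{equation}\label{eq:quiet}
\|V_s^t\|_r^2\le\delta^{14/\gamma}\sigma^2|t-s|\qquad\text{for all }s,t\in[t_o-2d,t_o-d].
\end{equation}
Then, with a constant $c$ independent of $\delta$,
\[
\|\partial_tu(t_o)\|_{\delta\rho}\le c\delta^{\kappa^2/2}\sigma.
\]
\end{lemma}

\begin{proof}
Since $2d\le c_o\tau_\rho\le c_o\tau_r$, Lemmas~\ref{lem:glue} and \ref{lem:energy} are available on $[t_o-2d,t_o]$ for both cylinders. Let $h=\delta d$, so that $c_o\delta^6\tau_r\le h\le\tau_r$. Let $t\in J:=[t_o-2d,t_o-d-h]$. We apply the first inequality in \eqref{eq:glue} on the larger cylinder, for which $\theta^{p-2}=r^2/\tau_r$. In view of \eqref{eq:quiet}, it gives
\[
r\|\E D_hu(t)\|_r\le c\sigma\,\frac{\tau_r}h\Big(\delta^{14/\gamma}\frac h{\tau_r}\Big)^{\frac\gamma2}\le c\delta\sigma.
\]
We also have $\|D_hu(t)\|_r\le\sigma$. Hence \eqref{eq:korn} yields $\|D_hu(t)\|_\rho\le c\delta\sigma$.

We now pass to the smaller cylinder. By \eqref{eq:diff},
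\[
\fint_Jy_\rho\dd t\le c\sigma^2(\delta^2+\delta+\delta^{2\kappa}).
\]
Averaging \eqref{eq:energy} with $t=t_o$ over $s\in J$, we conclude that $y_\rho(t_o)\le c\delta^{\kappa^2}\sigma^2$. Finally, $\zeta=1$ on $B_{\delta\rho}$, so that \eqref{eq:y} and \eqref{eq:Pi2} imply
\[
\|\partial_tu(t_o)\|_{\delta\rho}\le y_\rho(t_o)^{1/2}+\|\nabla\Pi\partial_tu(t_o)\|_{\delta\rho}\le c\delta^{\kappa^2/2}\sigma+c\delta\sigma.\qedhere
\]
\end{proof}

\section{Proof of H\"older continuity}\label{sec:proof}

In this section $u$ is a strong solution of \eqref{eq:NS}. We fix a ball $B$ whose concentric enlargement $16B$ is compactly contained in $\Omega$, and a compact interval $I_o\subset(0,T)$. It suffices to prove the assertion of Theorem~\ref{thm:main} on $\frac12B\times I_o$.

\subsection{Reduction to the Stokes system}

\begin{lemma}\label{lem:start}
For every $k<\infty$ we have
\[
\esssup_{0<t<T}\big([S(t)]_{8B}+\|S(t)\|_{L^k(8B)}+\|u(t)\|_{W^{1,k}(8B)}\big)<\infty.
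\]
Moreover, with $g:=f-(u\cdot\nabla)u$, the system \eqref{eq:Stokes} and the properties \eqref{eq:standing} hold on $4B\times(0,T)$. Finally, there is $\kappa=\kappa(p,q,\kappa_o)\in(0,\gamma/2]$ such that
\[
g\in C^{0,\kappa}\big([0,T];L^q(4B)\big).
\]
\end{lemma}

\begin{proof}
For almost every $t$, the field $u(t)$ solves the stationary system with right-hand side $f-\partial_tu-\Div(u\otimes u)$. By \eqref{ass:u} and Lemma~\ref{lem:stat}, the seminorms $[S(t)]_{8B}$ are essentially bounded. The other two bounds follow from the inequalities of John--Nirenberg and Korn. In particular, $g\in L^\infty(0,T;L^2(8B))$.

Lemma~\ref{lem:cacc} now gives $\|V_s^t\|^2_{L^2(4B)}\le C|t-s|$ for almost all $s,t$. By Lemma~\ref{lem:alg} with $\sigma=1$ and $S_o=0$, and by H\"older's inequality, $S$ and $\E u$ belong to $C^{0,\gamma/2}([0,T];L^2(4B))$. Korn's inequality gives the same for $\nabla u$, since $u$ is Lipschitz with values in $L^2$. Interpolating with the bound in $W^{1,2q}$, we see that $u$ is H\"older continuous with values in $W^{1,q}(4B)\subset L^\infty(4B)$, with an exponent that depends only on $p$ and $q$. Together with \eqref{ass:f}, this proves the assertion on $g$.
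\end{proof}

From now on, $\kappa$ is the exponent from this lemma.

\subsection{Construction of the intrinsic cylinders}

For $(x_o,t_*)\in B\times I_o$ and small $r>0$ we define
\[
\mathcal N(r):=\esssup_{|t-t_*|<r}\Big([S(t)]_{B_r}+\|\partial_tu(t)\|_r\Big).
\]
This is a non-decreasing function of $r$. By Lemma~\ref{lem:start} there is $M\ge1$ such that $\mathcal N(r)\le M$ for all small $r$, uniformly in $(x_o,t_*)$. We fix $a=a(p,q)>0$ with
\[
2a\le1-\tfrac2q\qquad\text{and}\qquad a|m|\le\tfrac12.
\]
Let $\delta\in(0,\frac14]$ be a number that will be chosen in terms of $p,\nu,L,q,\kappa_o$ alone. Let $R_o\in(0,1]$ be small, depending on $\delta$, $B$, $I_o$ and the solution, but not on $(x_o,t_*)$. We consider $R$ and $\sigma$ with
\begin{equation}\label{eq:hyp}
0<R\le R_o,\qquad R^a\le\sigma\le M,\qquad\mathcal N(2R)\le\sigma.
\end{equation}
By H\"older's inequality, the norm of $g$ in $C^{0,\kappa}([0,T];L^2(B_{2R}))$ is at most $CR^{2a}\le CR_o^a\sigma$. For small $R_o$ we therefore have, at all times,
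\begin{equation}\label{eq:gsmall}
\|g(t)\|_{2R}\le\delta\sigma,\qquad\|g_s^t\|_{2R}\le\sigma|t-s|^\kappa.
\end{equation}

Fix a Lebesgue time $t_o$ with $|t_o-t_*|<R$, and let $z_o=(x_o,t_o)$. For $0<\rho\le R$ we define $\theta_\rho$ by \eqref{eq:coupling} and put $\tau_\rho=\theta_\rho^{2-p}\rho^2$. The map $\rho\mapsto\tau_\rho$ need not be monotone. The corresponding difficulty is handled in \cite{Sch,GS,MSSS} by a rising sun construction. In our setting, the bound on the mean oscillation already makes the cylinders nested up to a constant.

\begin{lemma}\label{lem:cyl}
For $0<\rho\le r\le R$ we have
\begin{equation}\label{eq:nested}
\frac1c\Big(\frac\rho r\Big)^3\le\frac{\tau_\rho}{\tau_r}\le c\,\frac\rho r.
\end{equation}
If $R_o$ is small enough, then $Q_\rho^{(\theta_\rho)}(z_o)$ is $\sigma$-intrinsic for every $\rho\le R$.
\end{lemma}

\begin{proof}
Since $[S(t_o)]_{B_{2R}}\le\sigma$, the means of $S(t_o)$ over $B_\rho$ and $B_r$ differ by at most $c\sigma\log(er/\rho)$. Both $\theta_\rho^{p-1}$ and $\theta_r^{p-1}$ are at least $\sigma$. Hence their quotient and its reciprocal are bounded by $c\log(er/\rho)$. As $\tau_\rho=(\theta_\rho^{p-1})^{-m}\rho^2$, this proves \eqref{eq:nested}.

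The bound for $S$ in $L^{2/a}$ and \eqref{eq:hyp} give $R^a\le\theta_R^{p-1}\le CR^{-a}$. Thus, for small $R_o$,
\[
\tau_\rho\le c\tau_R\le CR^{3/2}\le R\le1.
\]
In particular, $\Lambda_\rho^{(\theta_\rho)}(t_o)\subset(t_*-2R,t_*+2R)$. Now \eqref{eq:sigma} follows from \eqref{eq:hyp} and \eqref{eq:gsmall}.
\end{proof}

\subsection{Stopping time argument}

By \eqref{eq:nested}, we may take $\delta$ so small that
\[
\delta^4\tau_r\le\tau_{\delta r}\le\tfrac14\tau_r\qquad\text{for all }r\le R.
\]
For $j\ge1$ we set
\[
\rho_j=\delta^jR,\qquad d_j=c_o\delta\tau_{\rho_j},\qquad J_j=[t_o-2d_j,t_o-d_j].
\]
Then $d_{j+1}\le d_j/4$. So the intervals $J_j$ are disjoint, each lies to the left of the next one, and all are contained in $[t_o-c_o\tau_R,t_o]$. We stop at the first index $j\ge2$ for which
\begin{equation}\label{eq:stop}
\|V_s^t\|_{R/4}^2\le\delta^{14/\gamma}\sigma^2|t-s|\qquad\text{for all }s,t\in J_j.
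\end{equation}

To see that this index exists and is bounded, suppose that \eqref{eq:stop} fails for $j=2,\dots,n$. Since $V$ is continuous in $L^2$, it then fails for a pair of Lebesgue times $s_j<t_j$ in each of these intervals. We apply \eqref{eq:energy} on the cylinder of radius $R$ to all consecutive pairs in the sequence
\[
s_2<t_2<s_3<\dots<s_n<t_n
\]
and add the results. The terms with $y_R$ telescope, and we obtain
\[
\frac{n-1}c\,\delta^{14/\gamma}\sigma^2\le y_R(s_2)+c\sigma^2\sum_{j=2}^n\Big(\frac{2d_j}{\tau_R}\Big)^{\kappa^2}\le c\sigma^2.
\]
Hence \eqref{eq:stop} holds for some $j\in\{2,\dots,j_o\}$, where $j_o$ depends only on $\delta,p,\nu,L$ and $\kappa$.

For this index we have $\rho_{j-1}\le R/4$. Thus Lemma~\ref{lem:small} applies with $\rho=\rho_j$ and $r=\rho_{j-1}$. With $\vartheta:=\delta^{j_o+1}$ we conclude that
\begin{equation}\label{eq:decayt}
\|\partial_tu(t_o)\|_{\vartheta R}\le c\delta^{\kappa^2/2}\sigma\qquad\text{for almost every }t_o\in(t_*-R,t_*+R).
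\end{equation}
Note that $\vartheta$ does not depend on $t_o$, although the cylinders and the stopping index do.

\subsection{Proof of the gradient estimate}

At almost every time $t_o$ as in \eqref{eq:decayt}, we apply Lemma~\ref{lem:stat} on $B_{\vartheta R}$ with right-hand side $g-\partial_tu$. Using \eqref{eq:hyp}, \eqref{eq:gsmall} and \eqref{eq:decayt}, we find
\[
\mathcal N(\delta\vartheta R)\le c\big(\delta^\beta+\delta+\delta^{\kappa^2/2}\big)\sigma.
\]
We now fix $\delta$ so small that the right-hand side is at most $\sigma/2$ and that $\delta^a\le\frac12$. This determines $R_o$ and $\lambda:=\frac12\delta\vartheta$. The number $\lambda$ depends only on $p,\nu,L,q$ and $\kappa_o$, and $\lambda^a\le\frac12$.

We have shown that \eqref{eq:hyp} for the pair $(R,\sigma)$ implies \eqref{eq:hyp} for the pair $(\lambda R,\sigma/2)$. Starting from $(R_o,M)$, we obtain $\mathcal N(2\lambda^iR_o)\le2^{-i}M$ for all $i\ge0$. Therefore
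\[
\mathcal N(r)\le Cr^{\alpha_o}\quad\text{for }r\le2R_o,\qquad\text{where }\alpha_o=\frac{\log2}{\log(1/\lambda)},
\]
uniformly in $(x_o,t_*)\in B\times I_o$. By Campanato's theorem, $S(t)$ is bounded in $C^{0,\alpha_o}(B)$ for $t\in I_o$. By \eqref{eq:equiv}, the inverse of $\A$ is H\"older continuous on bounded sets with exponent $\min\{1,\frac1{p-1}\}$. Hence $\E u(t)$ is bounded in $C^{0,\alpha_1}(B)$, where $\alpha_1=\alpha_o\min\{1,\frac1{p-1}\}$.

Since $\Div u=0$, we have $\Delta u=2\Div\E u$. Schauder's estimate thus bounds $u(t)$ in $C^{1,\alpha_1}(\frac12B)$, uniformly in $t\in I_o$. Finally, interpolation on $\frac12B$ gives
\[
\|\nabla u_s^t\|_{L^\infty}\le C\|u_s^t\|_{C^{1,\alpha_1}}^{\frac2{2+\alpha_1}}\|u_s^t\|_{L^2}^{\frac{\alpha_1}{2+\alpha_1}}\le C|t-s|^{\frac{\alpha_1}{2+\alpha_1}}\qquad\text{for }s,t\in I_o.
\]
Theorem~\ref{thm:main} follows with $\alpha=\alpha_1/(2+\alpha_1)$.\qed

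\section{The initial value problems}\label{sec:global}

To prove Theorem~\ref{thm:global}, we verify \eqref{ass:u} on $\Omega\times(T_o,T)$ for every $T_o>0$. We use Galerkin approximations, which we also denote by $u$. They are of class $C^1$ in time, and the constants $C$ below do not depend on the dimension of the Galerkin space.

In both cases the convergence to a weak solution is classical, see \cite{Lions,MNRR}. Indeed, under the bounds below the limit is an admissible test function, so that Minty's argument applies. By \eqref{eq:equiv} it also gives the convergence of $V$ in $L^2(\Omega_T)$.

In this section $\|\cdot\|$ is the norm of $L^2(\Omega)$. Let $\A=DF$ with $F(0)=0$, and put $\Phi(t)=\int_\Omega F(\E u(t))\dd x$ and $g=-(u\cdot\nabla)u$. Then $F(P)\approx|\V(P)|^2$. Testing with $u$ and with $\partial_tu$ gives
\begin{equation}\label{eq:basic}
\sup_{t}\|u\|^2+\int_0^T\Phi\dd t\le C,\qquad\|\partial_tu\|^2+2\Phi'\le\|g\|^2.
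\end{equation}

\subsection{The periodic problem}

We use trigonometric polynomials and test with $-\Delta u$. The convective term drops out, as is well known on $\T^2$. Writing $\Delta$ as a limit of second difference quotients and using \eqref{eq:equiv}, we get
\begin{equation}\label{eq:H1}
\sup_t\|u\|_{W^{1,2}}^2+\int_0^T\|\nabla V\|^2\dd t\le C.
\end{equation}
In particular, $|V|\le C$ on half of the torus at each time. The inequalities of Sobolev--Poincar\'e and Korn therefore give $\|u\|_{W^{1,4}}^p\le C(1+\|\nabla V\|^2)$. Moreover, for every $\varepsilon\in(0,1)$,
\begin{equation}\label{eq:interp}
\|u\|_{L^\infty}\le C_\varepsilon\|u\|_{W^{1,2}}^{1-\varepsilon}\|u\|_{W^{1,4}}^\varepsilon\le C_\varepsilon\|u\|_{W^{1,4}}^\varepsilon.
\end{equation}
The choice $\varepsilon=\frac12$ shows that $\int_0^T\|g\|^2\dd t\le C$. From \eqref{eq:basic} we infer
\begin{equation}\label{eq:weighted}
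\sup_t\,t\,\Phi(t)+\int_0^Tt\,\|\partial_tu\|^2\dd t\le C.
\end{equation}

Next, let $\tilde u$ be a second solution that is bounded in $W^{1,2}$. Put $z=u-\tilde u$ and $b=\mu+|\E u|+|\E\tilde u|$. Then
\begin{equation}\label{eq:z}
\frac12\frac{\mathrm d}{\mathrm dt}\|z\|^2+\nu\int_{\{b>0\}}b^{p-2}|\E z|^2\dd x\le\int|\E u||z|^2\dd x\le2k^2\|z\|^2+2\|\chi z\|^2,
\end{equation}
where $k\ge1$ and $\chi=(|\E u|^{1/2}-k)_+$. Since $p>1$, the function $\chi$ is a Lipschitz function of $V$. Hence $\|\chi\|_{W^{1,2}}\le C(1+\|\nabla V\|)$. We apply Strauss's inequality $\|\phi\|\le c\|\E\phi\|_{L^1}+c\|\phi\|_{L^1}$ from \cite{Str} to $\phi=\chi z$ and obtain
\[
\|\chi z\|^2\le c\int_{\{\chi>0\}}\chi^2b^{2-p}\dd x\int_{\{b>0\}}b^{p-2}|\E z|^2\dd x+C\big(1+\|\nabla V\|^2\big)\|z\|^2.
\]
Where $\chi>0$, we have $\chi^2\le b$ and $b\ge k^2$. The first integral on the right is thus at most $k^{2-2p}\|b\|^2\le Ck^{2-2p}$. For large $k$, the first term can be absorbed in \eqref{eq:z}. Gronwall's lemma and \eqref{eq:H1} then give
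\begin{equation}\label{eq:stab}
\|z(t)\|\le C\|z(s)\|\qquad\text{for }s\le t.
\end{equation}

For the Galerkin solution we take $\tilde u=u(\cdot+h)$ and let $h\downarrow0$. This yields $\|\partial_tu(t)\|\le C\|\partial_tu(s)\|$ for $s\le t$, and hence $\|\partial_tu(t)\|\le C/t$ by \eqref{eq:weighted}. All these bounds pass to the limit solution. The derivation of \eqref{eq:stab} also applies to the limit and any other weak solution in $L^\infty(0,T;W^{1,2})$, which proves uniqueness in this class.

It remains to bound $u$ for $t\ge T_o$. By \eqref{eq:H1}, the limit satisfies $u(t)\in W^{1,4}$ for almost every $t$. At such times we apply Lemma~\ref{lem:stat} with $G_o=-u\otimes u$ on finitely many balls. Together with the inequalities of John--Nirenberg and Korn and with \eqref{eq:interp}, it gives
\[
\|u(t)\|_{W^{1,4}}^{p-1}\le C\big(1+\|u(t)\|_{L^\infty}^2\big)\le C_\varepsilon\big(1+\|u(t)\|_{W^{1,4}}^{2\varepsilon}\big).
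\]
Choosing $2\varepsilon<p-1$, we see that $u$ is bounded on $\T^2\times(T_o,T)$. Hence Theorem~\ref{thm:main} applies.

Finally, let $p\ge2$. Then every weak solution is an admissible test function, and \eqref{eq:z} also holds with $b=|\E u|$. So \eqref{eq:stab} holds for an arbitrary weak solution $\tilde u$. For almost every $s$ we have $\tilde u(s)\in W^{1,2}$, and $\tilde u$ then agrees on $(s,T)$ with the regular solution that starts from $\tilde u(s)$. This proves part (i).

\subsection{The no-slip problem}

Let $p>2$. The inequalities of H\"older, Gagliardo--Nirenberg and Korn, together with the bound for $\|u\|$, give
\[
\|g\|^2\le\|u\|_{L^{2p/(p-2)}}^2\|\nabla u\|_{L^p}^2\le C\|\nabla u\|_{L^p}^{\frac{2p}{p-1}}\le C(1+\Phi)^2.
\]
We insert this in \eqref{eq:basic} and apply Gronwall's lemma, starting from a time in $(0,T_o)$ at which $\Phi\le C/T_o$. This shows
\begin{equation}\label{eq:dir}
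\sup_{T_o\le t\le T}\big(\|u\|_{W^{1,p}}+\|u\|_{L^\infty}+\|g\|\big)+\int_{T_o}^T\|\partial_tu\|^2\dd t\le C.
\end{equation}

For $\mu=0$, the usual estimate for the differentiated system does not control the convective term. We use Lemma~\ref{lem:abstract} instead. Let $\bar t\in(T_o,T]$ be a maximum point of $(t-T_o)\|\partial_tu(t)\|^2$ for the Galerkin solution, and set
\[
W=2\|\partial_tu(\bar t)\|,\qquad I=\big[\tfrac12(T_o+\bar t),\bar t\,\big].
\]
Then $\|\partial_tu\|\le W$ on $I$. We claim that $W^2|I|\le C$, and for this we may assume that $W$ is large. For $t_1,\dots,t_4\in I$, the Galerkin equations give
\begin{equation}\label{eq:gal}
\big\langle(\partial_tu)_{t_1}^{t_2},u_{t_3}^{t_4}\big\rangle=-\int_\Omega S_{t_1}^{t_2}:\E u_{t_3}^{t_4}\dd x+\big\langle g_{t_1}^{t_2},u_{t_3}^{t_4}\big\rangle.
\end{equation}
Taking $(t_3,t_4)=(t_1,t_2)$ and using $p>2$ and Korn's inequality, we obtain
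\[
\|u_{t_1}^{t_2}\|_{W^{1,p}}^p\le C\|V_{t_1}^{t_2}\|^2\le CW^2|t_2-t_1|.
\]
In view of \eqref{eq:dir}, this implies $\|g_{t_1}^{t_2}\|\le C(W^2|t_2-t_1|)^\kappa$, where now $\kappa=\min\{\frac1p,\frac14\}$. The last term in \eqref{eq:gal} is therefore bounded by
\[
W^2|t_4-t_3|\Big(\frac{|t_2-t_1|}\tau\Big)^\kappa,\qquad\text{where }\tau^\kappa=\frac{W^{1-2\kappa}}C.
\]
For large $W$ we have $\tau\ge T$. By \eqref{eq:equiv} and Lemma~\ref{lem:four}, we can then apply Lemma~\ref{lem:abstract} with $v=u$ and $U=c^{-1}V$. If $W$ is large enough, \eqref{eq:ii} gives
\[
\tfrac14W^2\le\|\partial_tu(s)\|^2+cW^2(T/\tau)^{\kappa^2}\le\|\partial_tu(s)\|^2+\tfrac18W^2\qquad\text{for all }s\in I.
\]
Integration over $I$ and \eqref{eq:dir} prove the claim.

Consequently, $(t-T_o)\|\partial_tu(t)\|^2\le C$ on $[T_o,T]$. This bound and \eqref{eq:dir} pass to the limit, which is thus a strong solution on $\Omega\times(2T_o,T)$. Since $T_o$ is arbitrary, Theorem~\ref{thm:main} gives part (ii), and Theorem~\ref{thm:global} is proved.\qed

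\begin{thebibliography}{99}

\bibitem{BK} J.~Burczak and P.~Kaplick\'y. Evolutionary, symmetric $p$-Laplacian. Interior regularity of time derivatives and its consequences. \emph{Commun. Pure Appl. Anal.} 15 (2016), 2401--2445.

\bibitem{DiB} E.~DiBenedetto. \emph{Degenerate parabolic equations}. Springer, New York, 1993.

\bibitem{DF} E.~DiBenedetto and A.~Friedman. H\"older estimates for nonlinear degenerate parabolic systems. \emph{J. Reine Angew. Math.} 357 (1985), 1--22.

\bibitem{DE} L.~Diening and F.~Ettwein. Fractional estimates for non-differentiable elliptic systems with general growth. \emph{Forum Math.} 20 (2008), 523--556.

\bibitem{DKS} L.~Diening, P.~Kaplick\'y and S.~Schwarzacher. Campanato estimates for the generalized Stokes system. \emph{Ann. Mat. Pura Appl.} (4) 193 (2014), 1779--1794.

\bibitem{DRW} L.~Diening, M.~R\r u\v zi\v cka and J.~Wolf. Existence of weak solutions for unsteady motions of generalized Newtonian fluids. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 9 (2010), 1--46.

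\bibitem{FS} J.~Frehse and S.~Schwarzacher. On regularity of the time derivative for degenerate parabolic systems. \emph{SIAM J. Math. Anal.} 47 (2015), 3917--3943.

\bibitem{GS} U.~Gianazza and S.~Schwarzacher. Self-improving property of degenerate parabolic equations of porous medium-type. \emph{Amer. J. Math.} 141 (2019), 399--446.

\bibitem{K} P.~Kaplick\'y. Regularity of flows of a non-Newtonian fluid subject to Dirichlet boundary conditions. \emph{Z. Anal. Anwend.} 24 (2005), 467--486.

\bibitem{KMS} P.~Kaplick\'y, J.~M\'alek and J.~Star\'a. Global-in-time H\"older continuity of the velocity gradients for fluids with shear-dependent viscosities. \emph{NoDEA Nonlinear Differential Equations Appl.} 9 (2002), 175--195.

\bibitem{Lad} O.~A.~Ladyzhenskaya. \emph{The mathematical theory of viscous incompressible flow}. Second edition, Gordon and Breach, New York, 1969.

\bibitem{Lions} J.-L.~Lions. \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}. Dunod, Paris, 1969.

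\bibitem{MNRR} J.~M\'alek, J.~Ne\v cas, M.~Rokyta and M.~R\r u\v zi\v cka. \emph{Weak and measure-valued solutions to evolutionary PDEs}. Chapman \& Hall, London, 1996.

\bibitem{MSSS} K.~Moring, C.~Scheven, S.~Schwarzacher and T.~Singer. Global higher integrability of weak solutions of porous medium systems. arXiv:1905.05499, 2019.

\bibitem{NS} J.~Ne\v cas and V.~\v Sver\'ak. On regularity of solutions of nonlinear parabolic systems. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 18 (1991), 1--11.

\bibitem{Sch} S.~Schwarzacher. H\"older--Zygmund estimates for degenerate parabolic systems. \emph{J. Differential Equations} 256 (2014), 2423--2448.

\bibitem{Ser} G.~A.~Seregin. Flow of two-dimensional generalized Newtonian fluid. \emph{Algebra i Analiz} 9 (1997), 167--200.

\bibitem{Str} M.~J.~Strauss. Variations of Korn's and Sobolev's inequalities. In \emph{Partial differential equations}, Proc. Sympos. Pure Math. 23, Amer. Math. Soc., Providence, 1973, 207--214.

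\bibitem{U} K.~Uhlenbeck. Regularity for a class of non-linear elliptic systems. \emph{Acta Math.} 138 (1977), 219--240.

\bibitem{W} J.~Wolf. On the local pressure of the Navier--Stokes equations and related systems. \emph{Adv. Differential Equations} 22 (2017), 305--338.

\end{thebibliography}
\end{document}
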